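\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}{Remark}

\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\calL}{\mathcal L}
\newcommand{\calE}{\mathcal E}
\newcommand{\calA}{\mathcal A}
\newcommand{\calK}{\mathcal K}
\newcommand{\calP}{\mathcal P}
\newcommand{\calR}{\mathcal R}
\newcommand{\calU}{\mathcal U}
\newcommand{\e}{\varepsilon}
\newcommand{\ho}{{\operatorname{hom}}}
\newcommand{\lin}{{\operatorname{lin}}}
\newcommand{\sym}{\operatorname{sym}}
\newcommand{\inn}{\operatorname{int}}
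\newcommand{\rk}{\operatorname{rk}}
\newcommand{\pr}{p_{\mathrm{rig}}}
\newcommand{\step}[1]{\medskip\noindent\textit{Step #1. }}

\title{Stochastic homogenization of diluted spring networks:\\ elasticity sets in at the rigidity threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The basic model for the onset of elasticity in disordered solids is a triangular network of Hookean springs in generic position, in which each spring is present with probability $p$. It has long been expected that its elastic moduli become positive at the threshold $\pr$ of rigidity percolation. We prove this. For $p<\pr$ all homogenized moduli vanish. For $p>\pr$ the homogenized elasticity tensor is positive definite, and the homogenized density of the nonconvex spring energy is comparable to the squared distance from the set of contractions. No moment condition on the inverse spring constants is needed. The main step is to show that rigidity is a local property throughout the supercritical phase: up to an event of exponentially small probability, the part of the infinite rigid cluster inside a ball is held rigid by the springs in a ball three times as large. We also prove that the density of floppy modes is continuously differentiable in $p$, including at $\pr$.
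\end{abstract}

\tableofcontents

\section{Introduction}

A homogenized energy describes a solid only if it resists small strains. For networks with degenerate random interactions, this can be much harder to decide than the existence of the homogenized energy. In the scalar case with independent weights the answer is classical: a diluted resistor network has positive effective conductivity as soon as the density of resistors exceeds the percolation threshold \cite{GK84,CC86,GM90}. For springs, connectivity is not enough, since springs can rotate about their endpoints at no cost. Feng and Sen \cite{FS84} observed numerically that the elastic moduli of a diluted spring network vanish at a much higher density than its conductivity. Since the work of Jacobs and Thorpe \cite{JT95} and of Moukarzel and Duxbury \cite{MD95}, this density has been identified, for networks in generic position, with the threshold $\pr$ at which an infinite \emph{rigid} cluster appears. The identification is the reason why the elastic transition is studied with combinatorial algorithms. To our knowledge it has not been proved.

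We prove it for the model of \cite{JT95}. Let $(\calL,\calE)$ be the triangular lattice, and place the vertex $x$ at a slightly and randomly displaced position $q(x)$. The energy of a deformation $y:\calL\to\R^2$ is
\begin{equation}\label{intro:energy}
 \sum_{e=[x,x']}\lambda_e\big(|y(x')-y(x)|-|q(x')-q(x)|\big)^2 ,
\end{equation}
where the spring constants $\lambda_e\geq0$ are independent, identically distributed and integrable. Set $p:=\PP[\lambda_e>0]$. Let $W_\ho$ be the homogenized density of \eqref{intro:energy}, and $Q_\ho$ that of its linearization at $y=q$. Denote by $\sigma(F)$ the largest singular value of $F$. Our main result, Theorem~\ref{T:1}, is the dichotomy
\begin{align*}
 p>\pr:&\qquad Q_\ho(A)\asymp|\sym A|^2,&& W_\ho(F)\asymp(\sigma(F)-1)_+^2,\\
 p<\pr:&\qquad Q_\ho\equiv0,&& W_\ho(I+A)=o(|A|^2).
\end{align*}

Previous rigorous work falls into two groups.
\begin{enumerate}[(i)]
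\item \textit{Homogenization.} Nonconvex energies on random lattices with uniform growth are homogenized in \cite{ACG11}. Neukamm, Sch\"affner and Schl\"omerkemper \cite{NSS17} allow degenerate weights under moment conditions on $\lambda$ and $\lambda^{-1}$. Planar spring energies like \eqref{intro:energy} are among their examples, and they ask whether their conditions for independent weights are critical. That paper is our starting point. Weaker moment conditions for integral functionals are treated in \cite{RR23}. These results exclude missing springs, and their lower bounds on $W_\ho$ carry information only at large strains. Linear spring networks are homogenized in \cite{NV18}, where a Korn inequality is assumed.
\item \textit{Rigidity percolation.} Holroyd \cite{H98} proved that $\pr$ lies strictly between the connectivity threshold and $1$. Numerically, $\pr\approx0.660$ \cite{JT95}. H\"aggstr\"om \cite{Ha01} proved that the infinite rigid cluster is unique. Holroyd \cite{H01} showed that free and wired boundary conditions produce the same rigid clusters for $p\neq\pr$, and left the case $p=\pr$ open. These results are qualitative and do not bound the stiffness of the cluster from below.
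\end{enumerate}

Two difficulties are absent from the scalar theory. First, rigidity is not local. A part of a rigid graph need not be rigid, and the springs that fix the distance of two nearby vertices may be arbitrarily far away. A rigid cluster therefore cannot be explored edge by edge, and the usual renormalization arguments have no starting point. Second, the energy is nonconvex, and a rigid graph usually has many non-congruent states of zero energy. We obtain the following new results.
\begin{itemize}
\item For every $p>\pr$ rigidity is local up to exponentially small errors (Theorem~\ref{T:2}). This is the counterpart for rigidity of the supercritical theory that underlies homogenization on percolation clusters.
\item Resistance to shear and to dilation appear at the same threshold, which depends neither on the law of the positive spring constants nor on that of the displacements. The lower bound holds for global minimizers of the nonconvex energy (Theorem~\ref{T:1}).
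\item For every $p\in(0,1)$, including $\pr$, clamping the network at infinity fixes only the infinite rigid cluster, and the density of floppy modes has no kink (Theorem~\ref{T:3}). This density plays the role of a free energy, and on Bethe lattices it does have a kink \cite{DJTM99}. In this thermodynamic sense the planar transition is not of first order.
\end{itemize}
We do not decide whether an infinite rigid cluster exists at $p=\pr$, and our proofs are restricted to two dimensions.

Section~\ref{sec:2} introduces the model and the facts from rigidity theory that we use. Section~\ref{sec:3} states the results and explains the steps of the argument. All proofs are in Section~\ref{sec:4}.

\subsection*{Notation}
\begin{itemize}
\item $b_1=(1,0)$, $b_2=(\frac12,\frac{\sqrt3}2)$, $b_3=b_2-b_1$, $\calL=\Z b_1+\Z b_2$ and $\calE=\{[x,x+b_i]:x\in\calL,\ 1\le i\le3\}$.
\item $|\cdot|$ is the Euclidean norm. $\|\cdot\|$ is the norm whose unit ball is the hexagon with corners $\pm b_i$. We set $H_r(x):=\{z\in\calL:\|z-x\|\le r\}$ and $H_r:=H_r(0)$.
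\item $\Lambda_n:=\{ib_1+jb_2:0\le i,j\le n-1\}$ and $\Lambda_n^\circ:=\{ib_1+jb_2:1\le i,j\le n-2\}$, with $i,j\in\Z$. Every edge of $\calE$ that touches $\Lambda_n^\circ$ has both endpoints in $\Lambda_n$.
\item A \emph{loop} $\gamma$ is a simple cycle of $(\calL,\calE)$, identified with its vertex set. Its edges need not carry springs. $\inn\gamma$ is the set of vertices strictly inside $\gamma$. An \emph{$r$-loop around $x$} is a loop in $\{r\le\|\cdot-x\|\le2r\}$ that surrounds $x$.
\item $u_e:=u(x')-u(x)$ for $e=[x,x']$.
\item For a graph $G$ and a vertex set $U$, $G[U]$ consists of the edges of $G$ with both endpoints in $U$, and $G-U$ of those with no endpoint in $U$.
\end{itemize}

\section{Setting of the problem}\label{sec:2}

\paragraph{The random network} The following assumption is in force throughout.
\begin{assumption}\label{A}
The reference positions are $q(x)=x+\xi_x$, where $(\xi_x)_{x\in\calL}$ are i.i.d.\ with an absolutely continuous law and $|\xi_x|\le\frac1{10}$. The weights $(\lambda_e)_{e\in\calE}$ are i.i.d., non-negative, integrable and independent of $\xi$.
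\end{assumption}
The graph $\omega:=\{e\in\calE:\lambda_e>0\}$ of \emph{open} edges is a Bernoulli bond percolation with parameter $p:=\PP[\lambda_e>0]$. We denote its law by $\PP_p$. Almost surely $q$ is \emph{generic}, i.e.\ its coordinates are algebraically independent over $\Q$. We only consider such $q$.

\paragraph{Energies and homogenized densities} Let $\calE_n:=\{[x,x+b_i]:x\in\Lambda_n,\ 1\le i\le3\}$. For $y,u:\calL\to\R^2$ set
\[
 E_n(y):=\sum_{e\in\calE_n}\lambda_e\big(|y_e|-|q_e|\big)^2,\qquad
 E^\lin_n(u):=\sum_{e\in\calE_n}\lambda_e\frac{(q_e\cdot u_e)^2}{|q_e|^2}.
\]
For $F,A\in\R^{2\times2}$ let $m_n(F)$ and $m_n^\lin(A)$ be the infima of $E_n(Fq+\phi)$ and $E_n^\lin(Aq+\phi)$ over all $\phi:\calL\to\R^2$ supported in $\Lambda_n^\circ$. The homogenized energies per vertex are given by the usual multi-cell formula, cf.\ \cite{NSS17}:
\begin{equation}\label{def:hom}
 W_\ho(F):=\lim_{n\to\infty}\frac{\EE[m_n(F)]}{n^2},\qquad Q_\ho(A):=\lim_{n\to\infty}\frac{\EE[m^\lin_n(A)]}{n^2}.
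\end{equation}
Test functions on disjoint translates of $\Lambda_n$ can be added, so both limits exist and equal the infimum over $n$. By the subadditive ergodic theorem \cite{AK81} they also hold almost surely without the expectation. The map $Q_\ho$ is a quadratic form, and its coefficients are the \emph{elastic moduli}.

\paragraph{Rigidity} Let $G$ be a finite or infinite graph with vertices in $\calL$. Its edges may be arbitrary pairs. The \emph{row} of a pair $e$ is the linear form $r_e(u):=q_e\cdot u_e$. A \emph{flex} of $G$ is a map $u:\calL\to\R^2$ with $r_e(u)=0$ for all $e\in G$. We call $u$ \emph{trivial} on $S\subset\calL$ if $u=a+tq^\perp$ on $S$ for some $a\in\R^2$ and $t\in\R$. The set $S$ is \emph{rigid in $G$} if every flex of $G$ is trivial on $S$. The graph $G$ is \emph{rigid} if its vertex set is rigid in $G$. By linear algebra, a pair is rigid in $G$ if and only if its row is a finite linear combination of rows of $G$. The two vertices of such a pair are connected in $G$. A rigid graph stays connected when one vertex is deleted.

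A \emph{circuit} is a minimal set of pairs with linearly dependent rows. The \emph{$M$-components} of a finite graph are the classes of edges under the equivalence relation ``equal or contained in a common circuit''. We use the following facts.
\begin{enumerate}[(R1)]
\item If two sets are rigid in $G$ and share two vertices, their union is rigid in $G$. Complete graphs are rigid.
\item Every circuit is a rigid graph. This is a consequence of Laman's theorem \cite{L70}, see \cite{GSS93}. Hence a finite set with at least two points that is rigid in $G$ lies in a finite rigid subgraph of $G$. Moreover, the $M$-components of a finite graph are rigid, and its row space is the direct sum of their row spaces.
\item (Jackson, Jord\'an and Szabadka \cite[Theorem 5.7]{JJS06}.) Let $G$ be finite with a single $M$-component, and let $v,v'$ be joined by three internally disjoint paths in $G$. If $|y_e|=|q_e|$ for all $e\in G$, then $|y(v)-y(v')|=|q(v)-q(v')|$.
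\end{enumerate}

\paragraph{Rigidity percolation and pinned vertices} The \emph{rigid clusters} of a graph are its maximal rigid subgraphs. By (R1) they partition its edges. As in \cite{H98}, set
\[
 \theta(p):=\PP_p[\,0\text{ belongs to an infinite rigid cluster of }\omega\,],\qquad \pr:=\inf\{p:\theta(p)>0\}\in(0,1).
\]
We say that $x$ is \emph{pinned in} a finite set $U\subset\calL$ if every flex of $\omega$ supported in $U$ vanishes at $x$. This property depends only on the edges that touch $U$. It persists if $\omega$ grows or $U$ shrinks. We set
\[
 B=B(\omega):=\{x\in\calL:\text{every finitely supported flex of $\omega$ vanishes at }x\}.
\]
All these notions are determined by ranks of finite matrices whose entries are integer polynomials in $q$. They therefore do not depend on the generic $q$, and they are covariant under all symmetries of $(\calL,\calE)$.

\section{Main result}\label{sec:3}

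\begin{theorem}\label{T:1}
Suppose that Assumption~\ref{A} holds.
\begin{enumerate}[(a)]
\item If $p>\pr$, there exist $0<c\le C<\infty$ such that for all $F,A\in\R^{2\times2}$
\begin{gather}
 c\,(\sigma(F)-1)_+^2\le W_\ho(F)\le C\,(\sigma(F)-1)_+^2,\label{eq:W}\\
 c\,|\sym A|^2\le Q_\ho(A)\le C\,|\sym A|^2.\label{eq:Q}
\end{gather}
\item If $\theta(p)=0$, and in particular if $p<\pr$, then $Q_\ho\equiv0$ and $W_\ho(I+A)=o(|A|^2)$ as $A\to0$.
\end{enumerate}
\end{theorem}

The density $W_\ho$ vanishes on contractions even for $p=1$, because a planar network can be folded. Estimate \eqref{eq:W} says that above $\pr$ dilution creates no other soft deformation. It rests on the following description of the supercritical phase.

\begin{theorem}[Rigidity is local]\label{T:2}
Let $p>\pr$. There exist $c,C\in(0,\infty)$ such that for every $r\in\N$ the following statements hold with probability at least $1-Ce^{-cr}$:
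\begin{enumerate}[(a)]
\item $B$ contains an $r$-loop around $0$;
\item $B\cap H_r$ is rigid in $\omega[H_{3r}]$;
\item every finite rigid cluster that meets $H_{r-1}$ is contained in $H_{2r}$.
\end{enumerate}
\end{theorem}

The third theorem identifies the set $B$ and also applies at the threshold. The uniqueness statement in it is due to \cite{Ha01}. For $p\ne\pr$, the irrelevance of the boundary condition goes back to \cite{H01}.

\begin{theorem}[Boundary conditions and floppy modes]\label{T:3}
Let $0<p<1$.
\begin{enumerate}[(a)]
\item Almost surely, for every flex $u$ of $\omega$ and every finite $U\subset\calL$ there is a finitely supported flex $v$ of $\omega$ such that $u-v$ is trivial on $U$.
\item Almost surely there is at most one infinite rigid cluster. If there is one, its vertex set is $B$. Otherwise $B=\emptyset$.
\item The density of floppy modes
\[
 f(p):=\lim_{n\to\infty}n^{-2}\,\EE_p\big[\dim\{u|_{\Lambda_n}:u\text{ is a flex of }\omega[\Lambda_n]\}\big]
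\]
exists and is continuously differentiable on $(0,1)$.
\end{enumerate}
\end{theorem}

\begin{remark}[The critical point]
By Theorem~\ref{T:3}, $\theta(p)=\inf_R\PP_p[0\text{ is pinned in }H_R]$. Thus $\theta$ is right-continuous. Lemma~\ref{L:upper} below bounds the moduli by a multiple of $\theta(p)$. For Bernoulli weights they therefore tend to zero as $p\downarrow\pr$, provided that $\theta(\pr)=0$. We do not prove that $\theta(\pr)=0$.
\end{remark}

\subsection{Outline of the proof of Theorem~\ref{T:1}}

We first prove Theorem~\ref{T:3}, by adapting the rounding argument of Aizenman and Wehr \cite{AW90} to the rank of the rigidity matrix. Part (b) of Theorem~\ref{T:1} and the upper bound in \eqref{eq:W} are then contained in the next lemma.

\begin{lemma}[Upper bounds]\label{L:upper}
With an absolute constant $C$ we have
\begin{enumerate}[(a)]
\item $W_\ho(F)\le C\,\EE[\lambda_e]\,(\sigma(F)-1)_+^2$;
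\item $W_\ho(I+A)\le Q_\ho(A)+o(|A|^2)$ as $A\to0$;
\item $Q_\ho(A)\le Cp^{-1}\EE[\lambda_e]\,\theta(p)\,|A|^2$ if $0<p<1$.
\end{enumerate}
\end{lemma}

The lower bounds are the main task. In place of an exploration of the rigid cluster we use that loops screen flexes.

\begin{lemma}[Screening]\label{L:screen}
Let $\gamma$ be a loop.
\begin{enumerate}[(a)]
\item A flex of $\omega[\gamma\cup\inn\gamma]$ that vanishes on $\gamma$ also vanishes on $B\cap\inn\gamma$.
\item If $\gamma\subset B$, then every vertex of $\inn\gamma$ that is pinned in $\inn\gamma$ belongs to $B$.
\end{enumerate}
\end{lemma}

The set $B$ is a dependent site percolation for which no rate of mixing is known a priori. However, it is connected, symmetric and increasing in $\omega$. This suffices to find loops at some scales, by the weak Russo--Seymour--Welsh argument of Bollob\'as and Riordan \cite{BR06} in the form given by Duminil-Copin, Sidoravicius and Tassion \cite{DST16}.

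\begin{lemma}[One loop]\label{L:one}
Let $\pr<p<1$. There is an infinite set $\mathcal S\subset100\N$ with the following property. For each fixed $j\in\N_0$ and $r=2^j\ell$, the probability that $B$ contains a loop around $0$ in $\{1.4r\le\|\cdot\|\le1.6r\}$ tends to $1$ as $\ell\to\infty$ in $\mathcal S$.
\end{lemma}

By Lemma~\ref{L:screen}(b), membership in $B$ is a local event inside such a loop. We can therefore apply a sharp threshold theorem, and a small increase of $p$ multiplies the loops.

\begin{lemma}[Many loops]\label{L:many}
Let $\pr<p<1$ and $D>0$. There exist $K\ge4$ in $\N$ and an infinite set $\mathcal S\subset100\N$ with the following property. With probability tending to $1$ as $\ell\to\infty$ in $\mathcal S$, the set $B\cap H_{K\ell-1}$ contains at least $D\log\ell$ disjoint loops around $0$, the innermost of which is an $\ell$-loop.
\end{lemma}

These loops are rigid in the infinite network, but they may be very flexible in a finite part of it. The key observation is that the number of degrees of freedom cannot increase from one loop to the next one inside, while a few additional random edges remove a fixed fraction of them at each loop. This is related to the sprinkling argument of Benjamini and Tassion \cite{BT17}, with dimensions in place of numbers of clusters, and to Karger's sampling theorem for matroids \cite{K98}.

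\begin{lemma}[Bracing]\label{L:brace}
Fix a configuration $\omega$, $R\in\N$ and disjoint loops $\gamma_1,\dots,\gamma_N\subset B(\omega)\cap H_{R-1}$ around $0$, ordered from the outside to the inside. Let $\eta$ have law $\PP_\e$. Then
\[
 \PP_\e\big[\gamma_N\text{ is not rigid in }(\omega\cup\eta)[H_R]\big]\le2\,\#H_R\,\big(1-(\e/4)^{12}\big)^N.
\]
\end{lemma}

The last two lemmas give a finite-size criterion. Define the increasing event
\[
 \calR_{K,\ell}(x):=\{\text{some $\ell$-loop around $x$ is rigid in }\omega[H_{K\ell}(x)]\}.
\]

\begin{proposition}[Finite-size criterion]\label{P:fs}
For every $p>\pr$ there exist $K\ge4$ and an infinite set $\mathcal S\subset100\N$ such that $\PP_p[\calR_{K,\ell}(0)]\to1$ as $\ell\to\infty$ in $\mathcal S$.
\end{proposition}

Since $K$ does not depend on $\ell$, Theorem~\ref{T:2} follows by coarse graining. For the nonconvex energy we must also control the other states of zero energy. It suffices that rigidity survives the deletion of two vertices.

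\begin{lemma}[Nonlinear estimate]\label{L:global}
Let $G$ be a finite graph and let $v,v'$ be non-adjacent vertices. Suppose that $\{v,v'\}$ is rigid in $G-Z$ for every $Z\subset\calL\setminus\{v,v'\}$ with $\#Z\le2$. Then there is $C=C(G,q)<\infty$ such that for all $y:\calL\to\R^2$
\begin{equation}\label{eq:global}
 \big||y(v)-y(v')|-|q(v)-q(v')|\big|\le C\Big(\sum_{e\in G}(|y_e|-|q_e|)^2\Big)^{1/2}.
\end{equation}
\end{lemma}

We have no moment bound on $C(G,q)$. Blocks in which this constant is large are simply discarded in a second coarse graining, which leads to the last step.

\begin{proposition}[Lower bound]\label{P:lower}
If $p>\pr$, there is $c>0$ such that $W_\ho(F)\ge c\,(\sigma(F)-1)_+^2$ for all $F$.
\end{proposition}

\section{Proofs}\label{sec:4}

We use four standard tools from percolation theory.
\begin{enumerate}[(P1)]
\item By Harris' inequality, increasing events $\calA_1,\dots,\calA_k$ satisfy $\prod_i\PP_p[\calA_i^c]\le\PP_p[(\bigcup_i\calA_i)^c]$.
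\item (Friedgut and Kalai \cite[Theorem 2.1]{FK96}.) There is an absolute constant $C_*$ with the following property. Let $\calA\subset\{0,1\}^m$ be increasing and invariant under a transitive group of permutations of the coordinates, and let $0<\delta<\frac12$. If $\PP_p[\calA]>\delta$, then $\PP_{p'}[\calA]>1-\delta$ whenever $1\ge p'\ge p+C_*\log(1/(2\delta))/\log m$.
\item (Cf.\ \cite{ACCFR}.) If $\calA$ is increasing and depends on finitely many edges, and $p<p'$, then
\[
 \PP_{p'}\big[\omega-Z\notin\calA\text{ for some $Z\subset\calL$ with }\#Z\le k\big]\le(1-p/p')^{-6k}\,\PP_p[\calA^c].
\]
Indeed, $\PP_p$ arises from $\PP_{p'}$ by deleting each edge with probability $1-p/p'$, and at most $6k$ edges touch $Z$.
\item (Liggett, Schonmann and Stacey \cite{LSS97}.) Fix a range of dependence and $s<1$. A site or bond percolation on $\calL$ or $\Z^2$ with this range dominates Bernoulli percolation with parameter $s$, provided its marginals are close enough to $1$.
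\end{enumerate}
The constants $c,C\in(0,\infty)$ may change from line to line.

\subsection{Boundary conditions and floppy modes: Theorem~\ref{T:3}}

\begin{proof}[Proof of Theorem~\ref{T:3}]
For $e\in\calE$ let $\chi(e)$ be the indicator of the event that some flex $u$ of $\omega\setminus\{e\}$ has $r_e(u)\neq0$. Define $\chi_0(e)\le\chi(e)$ in the same way with finitely supported flexes.

\step{1} We claim that $\chi(e)=\chi_0(e)$ almost surely.

By symmetry, $\delta:=\EE_p[\chi(e)-\chi_0(e)]$ does not depend on $e$. Suppose that $\delta>0$. Let $\rk_n(\omega)$ be the rank of the rows of $\omega[\Lambda_n]$. Let $\rk^\circ_n(\omega)$ be the rank of their restrictions to maps supported in $\Lambda_n^\circ$. The restriction deletes at most $8n$ columns, so
\begin{equation}\label{eq:Delta}
 0\le\Delta_n:=\rk_n-\rk_n^\circ\le8n.
\end{equation}
Opening an edge $e\in\calE[\Lambda_n]$ raises $\rk_n$ exactly when $r_e$ is non-zero on some flex of $\omega[\Lambda_n]\setminus\{e\}$. This is the case if $\chi(e)=1$. It raises $\rk_n^\circ$ exactly when there is such a flex supported in $\Lambda_n^\circ$. In that case $\chi_0(e)=1$, and $\rk_n$ is raised as well. Hence
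\[
 I_n:=\sum_{e\in\calE[\Lambda_n]}\big(\Delta_n(\omega\cup\{e\})-\Delta_n(\omega\setminus\{e\})\big)\ge\sum_{e\in\calE[\Lambda_n]}\big(\chi(e)-\chi_0(e)\big)\ge0 .
\]
By the ergodic theorem, $\PP_p[I_n<\delta n^2]\to0$.

Fix $T>0$ and let $p\le s\le p+T/n$. The variable $I_n$ depends on at most $3n^2$ edges. On these edges, the density of $\PP_s$ with respect to $\PP_p$ has second moment at most
\[
 \Big(1+\frac{(s-p)^2}{p(1-p)}\Big)^{3n^2}\le\exp\Big(\frac{3T^2}{p(1-p)}\Big).
\]
By the Cauchy--Schwarz inequality, $\PP_s[I_n<\delta n^2]\to0$ uniformly in these $s$. Russo's formula and \eqref{eq:Delta} give
\[
 8n\ge\EE_{p+T/n}[\Delta_n]-\EE_p[\Delta_n]=\int_p^{p+T/n}\EE_s[I_n]\,ds\ge(1-o(1))\,T\delta n .
\]
This is false for $T>8/\delta$.

\step{2} Proof of (a).

Let $\calK(\omega)$ be the space of flexes and $\calK_0(\omega)$ the subspace of finitely supported ones. Choose $R\ge1$ with $U\subset H_R$. Pass from $\omega$ to $\omega':=\omega\cup\calE[H_R]$ by opening the edges of $\calE[H_R]$ in a fixed order. The law of each intermediate configuration is absolutely continuous with respect to $\PP_p$. By Step~1, each new edge therefore imposes a non-trivial constraint on $\calK$ if and only if it does so on $\calK_0$. Thus the natural injection
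\[
 \calK_0(\omega)/\calK_0(\omega')\to\calK(\omega)/\calK(\omega')
\]
is a map between spaces of the same finite dimension, and $\calK(\omega)=\calK_0(\omega)+\calK(\omega')$. By (R1), the elements of $\calK(\omega')$ are trivial on $H_R$.

\step{3} Proof of (b).

A finitely supported map that is trivial on an infinite set vanishes on that set. So every infinite rigid cluster has its vertices in $B$. Conversely, suppose that $B\neq\emptyset$. By stationarity $B$ is then almost surely infinite, and by (a) each finite subset of $B$ is rigid in $\omega$. By (R2) and (R1), $B$ lies in a single rigid cluster. Every infinite rigid cluster shares two vertices with this one and hence equals it.

\step{4} Proof of (c).

Let $g(p):=\EE_p[\chi(e)]=\EE_p[\chi_0(e)]$. The first expectation is the decreasing limit, as $R\to\infty$, of the probability that $r_e$ is independent of the rows of $\omega[H_R]\setminus\{e\}$. The second is the increasing limit of the probability that a flex as in the definition of $\chi_0(e)$ exists with support in $H_R$. These probabilities are polynomials in $p$. Thus $g$ is both upper and lower semicontinuous on $(0,1)$. By Russo's formula and the first approximation, $n^{-2}\frac{d}{dp}\EE_p[\rk_n]\to3g(p)$ boundedly. Hence $f(p)=2-3\int_0^pg(s)\,ds$.
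\end{proof}

\subsection{Upper bounds: Lemma~\ref{L:upper}}

\begin{proof}[Proof of Lemma~\ref{L:upper}]
\step{1} Proof of (a) by folding.

Write $F=O\operatorname{diag}(\sigma_1,\sigma_2)O'$ with orthogonal $O,O'$ and $\sigma_i\ge0$, and fix $P\ge1$. If $\sigma_i\ge1$, let $h_i(t):=\sigma_it$. Otherwise let $h_i$ be a sawtooth function with slopes $\pm1$ and two kinks per period, such that $h_i(t)-\sigma_it$ is $P$-periodic. Set $Y(z):=O\big(h_1((O'z)_1),h_2((O'z)_2)\big)$. Then $Y(z)-Fz$ is bounded. If the segment between the reference positions of the endpoints of $e$ meets no fold line, then
\[
 |q_e|\le|(Y\circ q)_e|\le\max\{1,\sigma(F)\}\,|q_e| .
\]
We use $\phi:=(Y\circ q-Fq)\mathbf 1_{\Lambda_n^\circ}$ as a test function. The edges near fold lines contribute at most $C(F)\EE[\lambda_e]n^2/P+O(n)$ to the expected energy, and those near the boundary contribute $O(n)$. Let $n\to\infty$ and then $P\to\infty$.

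\step{2} Proof of (b).

Since $\frac45\le|q_e|\le\frac65$, we have for all $w\in\R^2$
\[
 (|q_e+w|-|q_e|)^2\le\frac{(q_e\cdot w)^2}{|q_e|^2}+C|w|^3 .
\]
Fix $n$, and let $\phi_A$ be the minimizer of least norm in the definition of $m_n^\lin(A)$. It is linear in $A$. Let $\Omega_M$ be the event that $\max|\phi_A|\le M|A|$ for all $A$. We test $m_n(I+A)$ with $\phi_A$ on $\Omega_M$ and with $0$ otherwise. This gives
\[
 n^2W_\ho(I+A)\le\EE[m_n^\lin(A)]+C(n,M)\,\EE[\lambda_e]\,|A|^3+C|A|^2\,\EE\Big[\mathbf 1_{\Omega_M^c}\sum_{e\in\calE_n}\lambda_e\Big].
\]
The quadratic forms $n^{-2}\EE[m_n^\lin]$ converge to $Q_\ho$ uniformly on the unit sphere. Divide by $n^2|A|^2$ and let $A\to0$, $M\to\infty$ and $n\to\infty$, in this order.

\step{3} Proof of (c).

Let $V$ be the set of endpoints of $\calE_n$. Let $G$ be the union of $\omega\cap\calE_n$ and the complete graph on $V\setminus\Lambda_n^\circ$. Let $G_0$ be the rigid cluster of $G$ that contains this complete graph. By (R2), $G_0$ is a union of $M$-components. So the row space of $G$ is the direct sum of those of $G_0$ and $G\setminus G_0$. Hence there is $\phi:V\to\R^2$ with
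\[
 r_e(\phi)=0\quad\text{for }e\in G_0,\qquad r_e(\phi)=-r_e(Aq)\quad\text{for }e\in G\setminus G_0 .
\]
Since $G_0$ is rigid, we may subtract a trivial map and assume that $\phi$ vanishes at the vertices of $G_0$. Then $\phi$, extended by zero, is admissible, and only edges of $G_0$ contribute to $E_n^\lin(Aq+\phi)$.

A flex of $\omega$ supported in $\Lambda_n^\circ$ is a flex of $G$ that vanishes on $V\setminus\Lambda_n^\circ$. So the vertices of $G_0$ are pinned in $\Lambda_n^\circ$. Using $\EE[\lambda_e\,|\,\omega]\le p^{-1}\EE[\lambda_e]$ we obtain
\[
 \EE[m_n^\lin(A)]\le Cp^{-1}\EE[\lambda_e]\,|A|^2\sum_{x\in\Lambda_n}\PP_p[x\text{ is pinned in }\Lambda_n^\circ].
\]
For fixed $R$, all but $O(n)$ of these probabilities are at most $\PP_p[0\text{ is pinned in }H_R]$. As $R\to\infty$ this tends to $\PP_p[0\in B]$, which equals $\theta(p)$ by Theorem~\ref{T:3}.
\end{proof}

\subsection{Loops of pinned vertices: Lemmas~\ref{L:screen}, \ref{L:one} and \ref{L:many}}

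\begin{proof}[Proof of Lemma~\ref{L:screen}]
By planarity, every edge that touches $\inn\gamma$ has both endpoints in $\gamma\cup\inn\gamma$. So if $u$ is as in (a), then $u\mathbf 1_{\inn\gamma}$ is a finitely supported flex of $\omega$. This proves (a). For (b), let $u$ be a finitely supported flex of $\omega$. It vanishes on $\gamma$, so $u\mathbf 1_{\inn\gamma}$ is a flex supported in $\inn\gamma$. Thus $u$ vanishes at every vertex of $\inn\gamma$ that is pinned in $\inn\gamma$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{L:one}]
By Theorem~\ref{T:3} and ergodicity, $B$ is almost surely an infinite connected subset of $(\calL,\calE)$. Hence we can choose integers $k_n\le n/10$ that increase to infinity so slowly that the event
\[
 \calU_n:=\{\text{all vertices of $B\cap H_{k_n}$ are connected within }B\cap H_n\}
\]
has probability tending to $1$. Moreover, $\delta_n:=\PP_p[B\cap H_{k_n}=\emptyset]^{1/24}$ is positive and tends to $0$.

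\step{1} Arms with controlled endpoints.

Let $n$ be even. The vertices on the top side of $H_n$ have integer abscissae in $[-\frac n2,\frac n2]$. For an interval $J$, let $\calA_n(J)$ be the increasing event that a path in $B\cap H_n$ joins $H_{k_n}$ to a vertex of the top side with abscissa in $J$. The boundary of $H_n$ consists of twelve congruent half-sides. So (P1) gives $\PP_p[\calA_n([0,\frac n2])^c]\le\delta_n^2$. Let $a_n$ be the largest integer in $[0,\frac n2]$ with
\begin{equation}\label{eq:out}
 \PP_p\big[\calA_n([a_n,\tfrac n2])^c\big]\le\delta_n .
\end{equation}
By maximality and (P1), we also have $\PP_p[\calA_n([0,a_n])^c]\le\delta_n$.

Since $a_n\le n$, there are infinitely many even $n$ with $a_{3n}+1\le4(a_n+1)$. From now on $n$ is of this kind. The integers in $[0,a_{3n}]$ are covered by four intervals of the form $[t,t+a_n]$. By (P1) there is an integer $t\in[0,\frac{3n}2]$ such that
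\begin{equation}\label{eq:in}
 \PP_p\big[\calA_{3n}([t,t+a_n])^c\big]\le\delta_{3n}^{1/4}.
\end{equation}

\step{2} Connecting two hexagons.

Set $x_n:=(t,\sqrt3\,n)\in\calL$, so that $2n\le\|x_n\|\le\frac52n$. The top sides of $H_n(x_n)$ and $H_{3n}$ lie on the same line. We apply \eqref{eq:out}, its mirror image and $\calU_n$, all translated by $x_n$. With probability tending to $1$ we find a path $\pi$ in $B\cap H_n(x_n)$ that joins two vertices of this line with abscissae at most $t-a_n$ and at least $t+a_n$, and that is connected to $H_{k_n}(x_n)$ within $B\cap H_n(x_n)$.

The path provided by \eqref{eq:in} starts below $H_n(x_n)$, never rises above the line, and ends on it between the endpoints of $\pi$. By planarity it meets $\pi$. Thus, with probability tending to $1$,
\begin{equation}\label{eq:link}
 H_{k_{3n}}\text{ is connected to }H_{k_{3n}}(x_n)\text{ within }B\cap H_{4n}.
\end{equation}

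\step{3} Conclusion.

Let $\ell:=100n$ and $r=2^j\ell$. The vector $x_n$ and its rotation by $\frac\pi3$ generate a triangular sublattice of $\calL$. It contains a closed nearest-neighbour path with at most $C2^j$ vertices that follows the curve $\{\|\cdot\|=1.5r\}$ at $\|\cdot\|$-distance at most $2n$. By symmetry and a union bound, with probability tending to $1$ the analogue of \eqref{eq:link} holds for each of its steps and the translate of $\calU_{3n}$ holds at each of its vertices. Concatenation gives a closed path in $B$ that winds once around $0$ and stays within distance $6n<r/10$ of the curve. It contains the required loop.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{L:many}]
Fix $\pr<p_0<p_1<p$, and let $\mathcal S$ be given by Lemma~\ref{L:one} for $p_0$. In Steps 1 and 2 we let $r=2^j\ell$, with $j$ fixed and $\ell\to\infty$ in $\mathcal S$. The exponents $c_0,c_1>0$ below depend only on $p_0,p_1,p$. In particular, they do not depend on $j$.

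\step{1} A polynomial bound.

Consider the increasing events
\begin{align*}
 \calP(x)&:=\{\text{some $r$-loop around $x$ consists of vertices pinned in }H_{4r}(x)\},\\
 \calP'(x)&:=\{\text{some loop around $x$ in $\{1.4r\le\|\cdot-x\|\le1.6r\}$}\\
 &\hspace{12em}\text{consists of vertices pinned in }H_{5r}(x)\}.
\end{align*}
We claim that $\PP_{p_1}[\calP(0)^c]\le r^{-c_0}$ for large $\ell$.

Both events depend only on $\omega[H_{5r+1}(x)]$. As in \cite{BR06}, we may therefore consider them on the torus $\calL/20r\calL$ without changing their probabilities. There the event $\calA:=\bigcup_x\calP'(x)$ is invariant under translations and under the rotation by $\frac\pi3$. These act transitively on the $1200r^2$ edges. By Lemma~\ref{L:one}, $\PP_{p_0}[\calA]\ge\frac12$ for large $\ell$. So (P2) gives $\PP_{p_1}[\calA^c]\le r^{-(p_1-p_0)/C_*}$.

If $\|x-x'\|\le0.4r$, then $\calP'(x)\subset\calP(x')$. Thus $\calA$ is contained in the union of the $10^4$ events $\calP(x')$ with $x'\in\frac r5\calL/20r\calL$. The claim follows from (P1), with $c_0=10^{-4}(p_1-p_0)/C_*$.

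\step{2} We claim that with $\PP_p$-probability tending to $1$, the set $B$ contains at least $c_1\log r$ disjoint $r$-loops around $0$.

Choose $c_1$ so that $k:=\lfloor c_1\log r\rfloor$ satisfies $(1-p_1/p)^{-6k}\le r^{c_0/2}$. By (P3) and Step~1, with probability at least $1-r^{-c_0/2}$ we have $\omega-Z\in\calP(0)$ whenever $\#Z\le k$. Suppose that this holds. Let $S$ be the set of vertices of the annulus $\{r\le\|\cdot\|\le2r\}$ that are pinned in $H_{4r}$.

Every lattice path that crosses the annulus contains more than $k$ vertices of $S$. Otherwise, take these vertices as $Z$. Isolated vertices are not pinned, so no vertex of the path is pinned for $\omega-Z$. This contradicts $\omega-Z\in\calP(0)$.

Let $d(z)$ be the least number of vertices of $S$ on a path in the annulus from its inner boundary to $z$. Each of the disjoint sets $\{z\in S:d(z)=i\}$, $1\le i\le k+1$, meets every crossing path. By the self-duality of site percolation on a triangulation, each of them contains an $r$-loop.

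Finally, apply Lemma~\ref{L:one} at scale $2r$ and use monotonicity in $p$. With probability tending to $1$, $B$ contains a loop around $0$ in $\{2.8r\le\|\cdot\|\le3.2r\}$. Its interior lies in $H_{4r}$, so $S\subset B$ by Lemma~\ref{L:screen}(b).

\step{3} Conclusion.

Fix an integer $J\ge D/c_1$ and set $K:=4^J$. Apply Step~2 with $r=4^i\ell$ for $i=0,\dots,J-1$. The corresponding annuli are disjoint and lie in $H_{K\ell-1}$. Together they contain at least $Jc_1\log\ell$ disjoint loops of $B$.
\end{proof}

\subsection{Local rigidity: Lemma~\ref{L:brace}, Proposition~\ref{P:fs} and Theorem~\ref{T:2}}

\begin{proof}[Proof of Lemma~\ref{L:brace}]
The \emph{wheel} of a vertex consists of the twelve edges of the six triangles around it. Each edge lies in four wheels. Give each pair (wheel, edge of that wheel) an independent mark with probability $\e/4$. The edges that receive a mark are dominated by $\PP_\e$, so we may assume that they belong to $\eta$. Call a vertex \emph{braced} if all twelve pairs of its wheel are marked. Vertices are braced independently with probability $\beta:=(\e/4)^{12}$.

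For $0\le i\le N$, let $X_i$ be the space of maps $H_R\to\R^2$ that are flexes of $\omega[H_R]$ and of the wheels of all braced vertices on $\gamma_1,\dots,\gamma_i$. It contains the trivial maps. Set
\[
 d_0:=2\,\#H_R,\qquad d_i:=\dim\big(X_i|_{\gamma_i}\big)-3\ge0\quad(i\ge1).
\]

Fix $i\ge1$ and condition on the bracing of $\gamma_1,\dots,\gamma_{i-1}$. Let $Y:=X_{i-1}|_{\gamma_i}$ and $d:=\dim Y-3$. We claim that $d\le d_{i-1}$. This is clear for $i=1$. For $i\ge2$, an element of $X_{i-1}$ that vanishes on $\gamma_{i-1}$ vanishes on $\gamma_i$, by Lemma~\ref{L:screen}(a). So $Y$ is a linear image of $X_{i-1}|_{\gamma_{i-1}}$, which proves the claim.

To each vertex $x$ of $\gamma_i$ assign the three rows of the complete graph on $x$ and its two neighbours along $\gamma_i$. Consecutive triples share two vertices. By (R1), the common kernel in $Y$ of all these rows consists of the trivial maps. We can therefore select $d$ of them that are linearly independent on $Y$. A wheel is rigid, so a row assigned to a braced vertex vanishes on $X_i$. Hence $d_i$ is at most the number of selected rows whose vertex is not braced. The conditional expectation of this number is $(1-\beta)d$.

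By induction, $\EE[d_N]\le(1-\beta)^Nd_0$. If $d_N=0$, then $\gamma_N$ is rigid in $(\omega\cup\eta)[H_R]$. The lemma follows from Markov's inequality.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:fs}]
Choose $\pr<p'<p$. A configuration with law $\PP_p$ is the union of independent configurations $\omega$ and $\eta$ with laws $\PP_{p'}$ and $\PP_\e$, for some $\e>0$. Apply Lemma~\ref{L:many} to $\omega$ with $D:=3(4/\e)^{12}$, and then Lemma~\ref{L:brace} with $R=K\ell$. This gives $\PP_p[\calR_{K,\ell}(0)^c]\le o(1)+C(K\ell)^2\ell^{-3}$ along $\mathcal S$.
\end{proof}

For coarse graining we use the triangular lattice $\Gamma:=\frac32\ell\calL$ and the following observation:
\begin{equation}\label{eq:cross}
 \text{$\ell$-loops around neighbouring sites of $\Gamma$ share at least two vertices.}
\end{equation}
Indeed, the region enclosed by such a loop contains the open hexagon of radius $\ell$ around its site and lies in the hexagon of radius $2\ell$. So the two regions overlap and neither contains the other. This is impossible for Jordan curves with at most one common point.

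\begin{proof}[Proof of Theorem~\ref{T:2}]
Call $x\in\Gamma$ good if $\calR_{K,\ell}(x)$ occurs. Measured in steps of $\Gamma$, the range of dependence of this process is bounded in terms of $K$. By Proposition~\ref{P:fs} and (P4) we can fix $\ell$ so that the good sites dominate a Bernoulli site percolation with parameter $0.999$. We may assume that $r\ge100K\ell$.

By Peierls' argument, with probability at least $1-Ce^{-cr}$ there is a cycle of good sites around $0$ in $\{1.4r\le\|\cdot\|\le1.6r\}$ that is connected to infinity by good sites. By \eqref{eq:cross} and (R1), the union of the rigid $\ell$-loops along this cycle is rigid in $\omega[H_{3r}]$. It contains an $r$-loop $\gamma$ around $0$. It is also part of an infinite set that is rigid in $\omega$, so $\gamma\subset B$. This is (a).

A flex of $\omega[H_{3r}]$ vanishes on $\gamma$ after subtraction of a trivial map. So Lemma~\ref{L:screen}(a) gives (b). Finally, a rigid cluster with vertices strictly inside and strictly outside $\gamma$ has two vertices on $\gamma$, because it has no cut vertex. By (R1) it is the infinite cluster. This is (c).
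\end{proof}

\subsection{The nonlinear estimate: Lemma~\ref{L:global}}

\begin{proof}[Proof of Lemma~\ref{L:global}]
\step{1} Reduction to one $M$-component.

Let $G_1,\dots,G_k$ be the $M$-components of $G$, and let $\bar r$ be the row of the pair $\{v,v'\}$. By (R2) there is a unique decomposition $\bar r=\sum_iw_i$ with $w_i$ in the row space of $G_i$. For every admissible $Z$, the row $\bar r$ is a combination of rows of $G-Z$. By uniqueness,
\begin{equation}\label{eq:wi}
 w_i\text{ lies in the row space of }G_i-Z .
\end{equation}
Taking singletons for $Z$, we see that $w_i(u)$ depends only on $u(v)$ and $u(v')$. Since $w_i$ vanishes on trivial maps, it is a multiple of $\bar r$. Choose $i$ with $w_i\ne0$. By \eqref{eq:wi}, $v$ and $v'$ are connected in $G_i-Z$ for every admissible $Z$. By Menger's theorem, (R3) applies to $G_i$. We replace $G$ by the rigid graph $G_i$ and denote its vertex set by $V$.

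\step{2} All states of zero energy are non-degenerate.

Let $\Phi(y):=(|y_e|^2)_{e\in G}$ for $y\in(\R^2)^V$. The maximal rank of $D\Phi$ is $\rho:=2\#V-3$, and it is attained on a dense open set. Let $\Sigma$ be the set where the rank is smaller. By the semialgebraic Sard theorem, $\Phi(\Sigma)$ has dimension less than $\rho$. So $\Phi^{-1}(\Phi(\Sigma))$ has empty interior. This set is semialgebraic and defined over $\Q$. It is therefore contained in the zero set of a non-zero rational polynomial, and does not contain $q|_V$. Thus at every $y$ with $\Phi(y)=\Phi(q)$, the kernel of $D\Phi(y)$ is the three-dimensional tangent space to the orbit of $y$ under rigid motions.

\step{3} Conclusion.

Write \eqref{eq:global} as $L(y)\le C\kappa(y)$, and suppose that $L(y_j)>j\kappa(y_j)$ for some sequence $(y_j)$. Since $G$ is connected, $\operatorname{diam}y(V)\le C(1+\kappa(y))$. It follows that $\kappa(y_j)\to0$. After translations and along a subsequence, $y_j\to y$ on $V$ with $\Phi(y)=\Phi(q)$. By (R3), $L(y)=0$.

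Compose $y_j$ with the rigid motion that brings it closest to $y$. Then $y_j-y$ is orthogonal to the orbit of $y$, and hence to $\ker D\Phi(y)$ by Step~2. For large $j$, Taylor's formula gives
\[
 L(y_j)\le2|y_j-y|\le C|\Phi(y_j)-\Phi(y)|\le C\kappa(y_j).
\]
This is a contradiction.
\end{proof}

\subsection{Lower bound: Proposition~\ref{P:lower} and Theorem~\ref{T:1}}

\begin{proof}[Proof of Proposition~\ref{P:lower}]
Choose $\lambda_0>0$ with $\PP[\lambda_e\ge\lambda_0]>\pr$. The density $W_\ho$ is monotone and homogeneous in the weights. We may therefore assume that $\lambda_e=\mathbf 1_{\{e\in\omega\}}$ and $\pr<p<1$. Fix $\pr<p_1<p_2<p$, and write $\omega=\omega'\cup\eta$ with independent $\omega'$ and $\eta$ of laws $\PP_{p_2}$ and $\PP_\e$. Constants denoted by $C$ do not depend on $F$, $y$ or $n$.

\step{1} Pairs that satisfy the hypothesis of Lemma~\ref{L:global}.

Take $K$ and $\mathcal S$ from Proposition~\ref{P:fs} for $p_1$. Call $x\in\Gamma$ \emph{sound} if $\omega'-Z\in\calR_{K,\ell}(x)$ whenever $\#Z\le2$. By (P3) and (P4) we can fix $\ell\in\mathcal S$ so that the sound sites dominate a Bernoulli site percolation with parameter $0.999$. For $M\ge4\ell+20$, call $s\in\Gamma$ a \emph{seed} if $\calE[H_M(s)]\subset\eta$.

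Let $N\ge10M+K\ell$ be a multiple of $\frac32\ell$. We identify $N\calL$ with $\Z^2$ through the basis $Nb_1,Nb_2$, and call the pairs $[z,z+Nb_i]$, $i=1,2$, \emph{bonds}. For $z\in N\calL$ let $s_z$ be the lexicographically first seed in $H_{N/10}(z)$. If there is none, let $s_z:=z$. Set $T_z:=\{s_z,s_z+b_1,s_z+b_2\}$. We say that a bond $[z,z']$ is \emph{linked} if $s_z$ and $s_{z'}$ are seeds and a path of sound sites in $H_{2N}(z)$ joins $H_{M/2}(s_z)$ to $H_{M/2}(s_{z'})$.

We claim that for a linked bond, all $v\in T_z$ and $v'\in T_{z'}$ satisfy the hypothesis of Lemma~\ref{L:global} with $G=\omega[H_{3N}(z)]$. Let $\#Z\le2$ and $s\in\{s_z,s_{z'}\}$. The triangles with a corner in $Z$ form at most two unit hexagons. These cannot enclose a region, and they contain at most four of the six triangles at any vertex outside $Z$. So the vertices of $H_{M-10}(s)\setminus Z$ are corners of an edge-connected family of triangles in $H_M(s)$ that avoid $Z$. By (R1), $H_{M-10}(s)\setminus Z$ is rigid in $G-Z$.

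Each site of the sound path is surrounded by an $\ell$-loop that is rigid in $G-Z$, and in particular avoids $Z$. The first and the last of these loops lie in $H_{M-10}(s_z)$ and $H_{M-10}(s_{z'})$. The claim now follows from \eqref{eq:cross} and (R1).

Next we estimate the probability that a bond is linked. For fixed $M$, both seeds exist with probability tending to $1$ as $N\to\infty$. They are determined by $\eta$, so they are independent of the sound sites. If the sound path does not exist, then a connected set of unsound sites meets every path of $\Gamma\cap H_{2N}(z)$ between the two hexagons. If this set has $k$ sites, then $k\ge cM/\ell$, and the set lies within distance $Ck\ell$ of $s_z$ or $s_{z'}$. By Peierls' argument this has probability at most $\sum_{k\ge cM/\ell}Ck^2e^{-ck}$, with absolute constants. So the probability that a bond is linked is as close to $1$ as we wish if we choose first $M$ and then $N$ large.

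\step{2} Good bonds and local isometries.

For $y:\calL\to\R^2$ set
\[
 \kappa_z(y):=\Big(\sum_{e\in\omega[H_{3N}(z)]}(|y_e|-|q_e|)^2\Big)^{1/2}.
\]
Call a bond $[z,z']$ \emph{good} if
\begin{equation}\label{eq:good}
 \big||y(v)-y(v')|-|q(v)-q(v')|\big|\le C_0\,\kappa_z(y)\qquad\text{for all $y$ and all }v,v'\in T_z\cup T_{z'} .
\end{equation}
A linked bond satisfies \eqref{eq:good} with some finite random constant. For $v\in T_z$ and $v'\in T_{z'}$ this is Lemma~\ref{L:global}, and all other pairs are open edges. Goodness depends only on the data in $H_{3N}(z)$. By (P4) we can thus fix $M$, $N$ and a deterministic $C_0$ so that the good bonds dominate a Bernoulli bond percolation on $\Z^2$ with parameter $0.99$.

Given $y$, let $g_z$ be an isometry of $\R^2$, possibly orientation reversing, that minimizes $\max_{T_z}|y-g_z\circ q|$. We claim that every good bond satisfies
\begin{equation}\label{eq:iso}
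 |g_z(x)-g_{z'}(x)|\le C\,(1+|x-z|)\,\kappa_z(y)\qquad\text{for all }x\in\R^2 .
\end{equation}
The triangles $q(T_z)$ are uniformly non-degenerate, because $|\xi_x|\le\frac1{10}$. It therefore suffices to find one isometry $g$ with $|y-g\circ q|\le C\kappa_z(y)$ on $T_z\cup T_{z'}$.

If $\kappa_z(y)$ exceeds a small constant, then by \eqref{eq:good} the translation with $g(q(s_z))=y(s_z)$ will do. Otherwise, by \eqref{eq:good} and polarization, the scalar products of the vectors $y(v)-y(s_z)$ differ from those of the vectors $q(v)-q(s_z)$ by at most $C\kappa_z(y)$. Consider the affine map that sends $q|_{T_z}$ to $y|_{T_z}$. By the polar decomposition, it is within $C\kappa_z(y)$ of an isometry $g$ on $q(T_z)$. A vector is stably determined by its scalar products with two sides of this triangle. So the estimate for $g$ extends to $T_{z'}$, and \eqref{eq:iso} follows.

\step{3} A regularized deformation.

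Let $\Box_\rho(z)$ be the box of radius $\rho$ around $z$ in $N\calL\simeq\Z^2$. Let $\mathcal C$ be the set of sites that are connected to infinity by good bonds, and let $\pi(z)$ be a point of $\mathcal C$ closest to $z$ in the maximum norm. Let $\rho_z$ be the least integer $\rho\ge2$ such that $\Box_\rho(z)$ meets $\mathcal C$ and a cycle of good bonds in $\Box_{3\rho}(z)$ surrounds $\Box_{2\rho}(z)$. By Peierls' argument,
\begin{equation}\label{eq:tail}
 \PP[\rho_z>\rho]\le Ce^{-c\rho}.
\end{equation}

Define $\tilde y(z):=g_{\pi(z)}(z)$ for $z\in N\calL$, and extend $\tilde y$ affinely on the triangles of $N\calL$. Let $z'$ be a corner of the cell $Y_z:=z+N([0,1]b_1+[0,1]b_2)$. Then $\pi(z)$ and $\pi(z')$ lie in $\Box_{2\rho_z}(z)$. Both are connected to the surrounding cycle, so a self-avoiding path of good bonds in $\Box_{3\rho_z}(z)$ joins them. Summing \eqref{eq:iso} along this path gives
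\[
 |\tilde y(z')-g_{\pi(z)}(z')|\le C\rho_z\sum_{\zeta\in\Box_{3\rho_z}(z)}\kappa_\zeta(y).
\]
Since $\sigma$ is a norm and $\sigma(\nabla g_{\pi(z)})=1$, we conclude that
\begin{equation}\label{eq:grad}
 \sigma(\nabla\tilde y)\le1+C\rho_z\sum_{\zeta\in\Box_{3\rho_z}(z)}\kappa_\zeta(y)\qquad\text{on }Y_z .
\end{equation}

\step{4} Conclusion.

Let $\mathcal D_n\subset N\calL$ be the set of sites with both coordinates in $[-\sqrt n,n+\sqrt n]$, and let $D_n$ be the union of their cells. Set
\[
 w_\zeta:=\sum_{z\in\mathcal D_n}\rho_z\,\mathbf 1_{\{\zeta\in\Box_{3\rho_z}(z)\}} .
\]
By \eqref{eq:tail} and Minkowski's inequality, $\EE[w_\zeta^2]^{1/2}\le C\sum_{z\in\mathcal D_n}e^{-c|z-\zeta|}$. Hence $\EE[\sum_\zeta w_\zeta^2]\le Cn^2$. For large $n$, the following event therefore has probability at least $\frac12$:
\[
 \sum_\zeta w_\zeta^2\le Cn^2\qquad\text{and}\qquad\rho_z\le n^{1/4}\text{ for all }z\in N\calL\cap D_n .
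\]
We work on this event. Let $y=Fq+\phi$ with $\phi$ supported in $\Lambda_{nN}^\circ$. We write $C_F$ for constants that may also depend on $F$.

If $z\in N\calL\cap\partial D_n$, then $T_{\pi(z)}$ lies outside $\Lambda_{nN}$, so $y=Fq$ on it. Consequently $|\tilde y(z)-Fz|\le C_Fn^{1/4}$. By the divergence theorem, the mean of $\nabla\tilde y$ over $D_n$ differs from $F$ by at most $C_Fn^{-3/4}$.

Each edge appears in a bounded number of the sums $\kappa_\zeta(y)^2$. Those with $w_\zeta\ne0$ involve at most $Cn^{3/2}$ edges outside $\calE_{nN}$, and $y=Fq$ on these edges. Thus
\[
 \sum_{\zeta:\,w_\zeta\ne0}\kappa_\zeta(y)^2\le CE_{nN}(y)+C_Fn^{3/2}.
\]
We average \eqref{eq:grad} over $D_n$ and use the convexity of $\sigma$ and the Cauchy--Schwarz inequality:
\[
 \sigma(F)-1\le\frac C{n^2}\sum_\zeta w_\zeta\kappa_\zeta(y)+C_Fn^{-3/4}\le C\Big(\frac{E_{nN}(y)}{n^2}\Big)^{1/2}+C_Fn^{-1/4}.
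\]
The event does not depend on $\phi$. So with probability at least $\frac12$ we have $n^{-2}m_{nN}(F)\ge c\,(\sigma(F)-1-C_Fn^{-1/4})_+^2$. Take expectations and let $n\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:1}]
Let $p>\pr$. Estimate \eqref{eq:W} is Proposition~\ref{P:lower} together with Lemma~\ref{L:upper}(a). The upper bound in \eqref{eq:Q} follows by testing with $\phi=0$. Let $\mu(A)$ be the largest eigenvalue of $\sym A$. Then $\sigma(I+tA)=1+t\mu(A)+O(t^2)$ as $t\downarrow0$. So Lemma~\ref{L:upper}(b) and \eqref{eq:W} give
\[
 Q_\ho(A)\ge\limsup_{t\downarrow0}t^{-2}W_\ho(I+tA)\ge c\,\mu(A)_+^2 .
\]
Since $Q_\ho(-A)=Q_\ho(A)$, the lower bound in \eqref{eq:Q} follows.

If $\theta(p)=0$, then $Q_\ho\equiv0$. This is trivial for $p=0$ and follows from Lemma~\ref{L:upper}(c) otherwise. Lemma~\ref{L:upper}(b) then gives $W_\ho(I+A)=o(|A|^2)$.
\end{proof}

\end{document}
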